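# Unipotent and nilpotent pieces in all types: closure order, a uniform formula, and singular pieces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xue proved that Lusztig's unipotent and nilpotent pieces of a classical group are the pieces defined by closure relations and the Springer correspondence. We prove this without case analysis for every reductive group, its Lie algebra and the dual of its Lie algebra, in every characteristic. We give one formula, valid in all types, for the piece containing a given orbit. The proofs rest on a stronger fact: the constant sheaf on a piece is the sheaf of nearby cycles of the corresponding orbit in characteristic 0. Finally, we disprove Lusztig's conjecture that pieces are smooth.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with Weyl group $W$ and Lie algebra $\mathfrak g$. Let $X$ be one of $G,\mathfrak g,\mathfrak g^*$. An *orbit* means a unipotent or nilpotent $G$-orbit in $X$.

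There are finitely many orbits. The Springer correspondence for trivial local systems gives an injection $\gamma$ from the set of orbits to $\operatorname{Irr}W$, normalized so that the regular orbit goes to the trivial character; see [L84, HS, X1, X2, X3] and their references.

Let $\mathcal O_\Delta$ ($\Delta\in\mathcal D$) be the nilpotent orbits of the complex group $G_{\mathbb C}$ with the same root datum, and order $\mathcal D$ by inclusion of closures. Let $E_\Delta$ be the Springer character of $\mathcal O_\Delta$. Lusztig [L05, L11] introduced *pieces* $H_\Delta\subset X$, which are unions of orbits indexed by $\mathcal D$. We recall their description in §2.

### Previous results

* For classical $G$ and $X=G,\mathfrak g$, Xue [X1] proved that the $H_\Delta$ are the Mizuno–Spaltenstein pieces; this is Theorem A(c) below. She computed the piece containing each orbit, type by type, and showed that special pieces are unions of pieces. In [X2] she treated $\mathfrak g^*$ for classical groups and computed its pieces and closure relations for $F_4$ ($p=2$) and $G_2$ ($p=3$).
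* For $X=G$, the closure relations in all types are in [Sp].
* Clarke and Premet [CP] proved, for all $G$ and $X$, that the pieces are the Hesselink strata and have point counts given by polynomials independent of $p$. Their theorem implies that the closure of a piece is a union of pieces. Lemaire [Le] verifies this separately for $X=G$, and notes that the closure diagrams of the exceptional Lie algebras in bad characteristic are not all in the literature.
* Premet [Pr], completing work of Lusztig, Xue and Voggesberger [Vo], proved that the alternative definition of pieces in [L11] gives the Hesselink strata in all types.
* Lusztig conjectured that pieces are smooth [L05, 1.1, $\mathfrak P_2$]. Smoothness is asserted for classical groups in [X1, §§1, 4.1], and is recorded as an open problem in [CP, §1.4].

### New results

Theorems A–C hold for all $G$, all $p$ and all three choices of $X$.

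**Theorem A.** *Let $c_\Delta$ be the dense orbit of $H_\Delta$. Then:*

*(a) $\overline{H_\Delta}=\bigsqcup_{\Delta'\le\Delta}H_{\Delta'}$, where $\le$ is the closure order over $\mathbb C$;*

*(b) $\gamma(c_\Delta)=E_\Delta$;*

*(c) $H_\Delta$ is obtained from the closure of $\gamma^{-1}(E_\Delta)$ by removing the closures of all strictly smaller orbits of the form $\gamma^{-1}(E_{\Delta'})$.*

For $e\in\mathcal O_\Delta$, let $\mathcal B_e$ be the complex Springer fibre. Let $L$ be the centralizer in $G_{\mathbb C}$ of a maximal torus of $C_{G_{\mathbb C}}(e)$, that is, the Bala–Carter Levi subgroup of $e$. Define the $W$-module
$$M_\Delta=H^*(\mathcal B_e)^{C_L(e)} .$$

**Theorem B.** *For every orbit $c$, the set $\{\Delta:\gamma(c)\text{ occurs in }M_\Delta\}$ has a greatest element, and this element labels the piece containing $c$. In particular, the label depends only on the character $\gamma(c)$, and not on $p$ or $X$.*

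Let $K$ be an algebraic closure of the fraction field of the Witt vectors of $k$, and let $\Psi$ be the nearby cycles functor from $X_K$ to $X_k$. Let $\Lambda$ be $\mathbb Z/\ell^n$ or $\overline{\mathbb Q}_\ell$, with $\ell\ne p$. For a locally closed subset $\Sigma$, write $\Lambda_\Sigma$ for its constant sheaf extended by zero. An orbit $c$ is *special* if $\gamma(c)$ is special. Its *special piece* is $\overline c$ minus the closures of the smaller special orbits.

**Theorem C.**

*(a) Regarding $\mathcal O_\Delta$ as an orbit in $X_K$, we have $\Psi(\Lambda_{\mathcal O_\Delta})\cong\Lambda_{H_\Delta}$.*

*(b) $H^i_c(H_\Delta,\Lambda)\cong H^i_c(\mathcal O_\Delta,\Lambda)$ for all $i$.*

*(c) Every special piece is the union of the pieces whose labels occur in the corresponding complex special piece, and it is rationally smooth.*

**Theorem D.** *Let $p=2$. For $G=SO_{2n}$ with $n\ge6$, the piece labelled $(5,3,3,1^{2n-11})$ is singular in each of $G$, $\mathfrak g$ and $\mathfrak g^*$. For $G$ simply connected of type $E_7$ or $E_8$, the unipotent piece labelled $A_3+A_2$ is singular.*

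Theorem A is Xue's theorem when $G$ is classical, and it can be read off from tables in those exceptional cases where complete tables exist. To my knowledge, its general statement and case-free proof are new. So are Theorems B, C and D, even for classical groups, apart from the first assertion of C(c) in the cases just mentioned. Theorem D corrects the smoothness assertion in [X1]; the description of the pieces given there is unaffected.

The proofs of Theorems A–C use the classification of orbits in characteristic $p$ only through the finiteness and the existence of $\gamma$ recalled above. The induction in §3 follows the pattern of Kirwan [Ki] and of the point count in [CP]. The use of Bruhat cells is modelled on [DLP]. Springer correspondences were compared by deformation in a different setting in [Ka]; see also [AHS].

## 2. Hesselink strata over $\mathbb Z$

In §§2–5, $G$ denotes a split reductive group scheme over $\mathbb Z$, with split maximal torus and Borel subgroup $T\subset B$. Fix a $W$-invariant rational inner product on $X_*(T)_{\mathbb Q}$.

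For the induction, §§2–3 allow $X$ to be either of the following:

* any $G$-module that is free of finite rank over $\mathbb Z$, with base point $o=0$;
* $G$ itself under conjugation, with base point $o=1$.

A geometric point $x$ is *unstable* if $\lim_{t\to0}\lambda(t)x=o$ for some cocharacter $\lambda$ of $G$. The unstable points form the *nullcone*. Its complement is denoted $X^{ss}$.

Let $\beta\in X_*(T)_{\mathbb Q}$ be dominant, with parabolic subgroup $P_\beta$ and Levi subgroup $L_\beta$. If $X$ is a module, put
$$Y_\beta=\bigoplus_{\langle\chi,\beta\rangle\ge1}X_\chi,\qquad Z_\beta=\bigoplus_{\langle\chi,\beta\rangle=1}X_\chi,$$
and let $p_\beta:Y_\beta\to Z_\beta$ be the projection. If $X=G$, let $Y_\beta$ be the product of the root subgroups with $\langle\alpha,\beta\rangle\ge1$. In this case let $Z_\beta$ be as for $\mathfrak g$, and let $p_\beta$ be the quotient by the root subgroups with $\langle\alpha,\beta\rangle>1$. In both cases $p_\beta$ is $P_\beta$-equivariant, with $P_\beta$ acting on $Z_\beta$ through $L_\beta$. For $X=G$ this can be checked over $\mathbb Q$, using the exponential.

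For $\beta\ne0$, let $L'_\beta$ be the kernel of the primitive character of $L_\beta$ that is a positive multiple of $(\beta,\cdot)$. It is split reductive, and its maximal torus has dimension $\dim T-1$. Let $Z_\beta^{ss}$ be the semistable locus for $L'_\beta$, and put
$$Y_\beta^{ss}=p_\beta^{-1}(Z^{ss}_\beta),\qquad S_\beta=G\cdot Y_\beta^{ss}.$$
For $\beta=0$, put $Y_0^{ss}=S_0=\{o\}$.

The following results of Kempf, Rousseau, Hesselink, Kirwan and Ness hold over every algebraically closed field. See [Ke, H1, Ki], and [CP] for arbitrary characteristic and for $X=G$.

**(H1)** Only finitely many $S_\beta$ are nonempty, and they partition the nullcone.

**(H2)** The map $G\times^{P_\beta}Y_\beta^{ss}\to S_\beta$ is bijective. Every point of $Y_\beta\setminus Y_\beta^{ss}$ lies in some $S_{\beta'}$ with $\|\beta'\|<\|\beta\|$.

We also use the theorem of Clarke and Premet.

**(H3)** For $X=G,\mathfrak g,\mathfrak g^*$, the nonempty strata are the pieces $H_\Delta=S_{\lambda_\Delta/2}$, where $\lambda_\Delta$ is the dominant cocharacter of an $\mathfrak{sl}_2$-triple for $\mathcal O_\Delta$. In characteristic 0, the piece $H_\Delta$ is the orbit labelled $\Delta$.

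These sets are the geometric fibres of schemes over $\mathbb Z$, as follows. The action map
$$\pi_\beta:G\times^{P_\beta}Y_\beta\to X$$
is proper; let $C_\beta$ be its image. There are only finitely many distinct $Y_\beta$, and the nullcone is the union of the $C_\beta$. So $X^{ss}$ is open over $\mathbb Z$. Applied to $(L'_\beta,Z_\beta)$, this shows that $Y_\beta^{ss}$ is open in $Y_\beta$. By (H1) and (H2),
$$S_\beta=C_\beta\setminus\pi_\beta\bigl(G\times^{P_\beta}(Y_\beta\setminus Y^{ss}_\beta)\bigr).$$
Thus $S_\beta$ is open in $C_\beta$, and its preimage under $\pi_\beta$ is $G\times^{P_\beta}Y^{ss}_\beta$. Give $S_\beta$ the reduced structure. The map
$$G\times^{P_\beta}Y^{ss}_\beta\longrightarrow S_\beta \tag{1}$$
is proper and bijective on geometric points, so it is a finite universal homeomorphism.

If the strata are listed by nondecreasing $\|\beta\|$, then (H2) shows that each initial segment has closed union. We call this the *norm filtration*.

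## 3. Two specialization theorems

Let $R$ be the valuation ring of $K$. Its spectrum has two points, with residue fields $k$ and $K$. We base change all the schemes of §2 to $R$. For such a scheme $Y$, let $i:Y_k\to Y$ and $j:Y_K\to Y$ be the inclusions, so that $\Psi=i^*Rj_*$.

Call a complex $\mathcal F$ on $Y$ *locally acyclic* if $\mathcal F\to Rj_*j^*\mathcal F$ is an isomorphism. In that case $\mathcal F_k=\Psi(\mathcal F_K)$. We use the following standard facts; see [HaS, §4] for this formalism.

* Local acyclicity is preserved by cones, direct summands and proper direct images.
* It is preserved by smooth pullback, and can be checked after a smooth surjective pullback.
* The constant sheaf on a smooth $R$-scheme is locally acyclic.

**Proposition 3.1.** *The sheaves $\Lambda_{S_\beta}$ and $\Lambda_{X^{ss}}$ on $X$ are locally acyclic. So is $\Lambda_\Sigma$ for every locally closed union $\Sigma$ of strata.*

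*Proof.* We use induction on $\dim T$, for all $(G,X)$ at once. The stratum $S_0$ is a closed section of $X$, so $\Lambda_{S_0}$ is locally acyclic.

Let $\beta\ne0$. By induction applied to $(L'_\beta,Z_\beta)$, the sheaf $\Lambda_{Z_\beta^{ss}}$ on $Z_\beta$ is locally acyclic. Both maps in
$$Z_\beta\longleftarrow G\times Y_\beta\longrightarrow G\times^{P_\beta}Y_\beta$$
are smooth and surjective. The preimages of $Z_\beta^{ss}$ and of $G\times^{P_\beta}Y_\beta^{ss}$ coincide. Hence $\Lambda_{G\times^{P_\beta}Y_\beta^{ss}}$ is locally acyclic on $G\times^{P_\beta}Y_\beta$. By (1), its direct image under the proper map $\pi_\beta$ is $\Lambda_{S_\beta}$, which is therefore locally acyclic.

The norm filtration now gives the assertion for $\Sigma$, and in particular for the nullcone. Since $X$ is smooth, $\Lambda_X$ is locally acyclic. The open–closed exact sequence gives the assertion for $X^{ss}$. ∎

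For $f:Y\to\operatorname{Spec}R$ and a complex $\mathcal F$ on $Y$, the two stalks of $Rf_!\mathcal F$ are related by a specialization map
$$R\Gamma_c(Y_k,\mathcal F_k)\to R\Gamma_c(Y_K,\mathcal F_K), \tag{2}$$
which is functorial in $\mathcal F$. Say that $Y$ has *constant cohomology* if (2) is an isomorphism for $\mathcal F=\Lambda$.

This property is unchanged by finite universal homeomorphisms and by products with affine spaces. If two of $Y$, an open subscheme and its closed complement have it, so does the third. A nonempty variety has nonzero top compactly supported cohomology. Hence, if $Y$ has constant cohomology,
$$Y_k=\varnothing\iff Y_K=\varnothing. \tag{3}$$

If $X$ is a module, call $D\subset X$ *admissible* if it is a $B$-stable submodule that is a direct summand over $\mathbb Z$. If $X=G$, call $D$ admissible if it is a $B$-stable subgroup that is a product of positive root subgroups. Each $Y_\beta$ is admissible.

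**Proposition 3.2.** *If $D$ is admissible, then every $D\cap S_\beta$, and also $D\cap X^{ss}$, has constant cohomology.*

*Proof.* We use induction on $\dim T$, for all $(G,B,X,D)$ at once. The scheme $D\cap S_0$ is a section. For $\beta\ne0$, the map (1) allows us to replace $D\cap S_\beta$ by
$$I=\{(gP_\beta,x):x\in D\cap gY_\beta^{ss}\}.$$
Filter $G/P_\beta$ by its Bruhat cells. Each cell $B\dot wP_\beta/P_\beta$ is parametrized as $b\dot wP_\beta$, with $b$ running over an affine space $\mathbb A^m\subset B$. Since $D$ is $B$-stable, the part of $I$ above this cell is isomorphic to
$$\mathbb A^m\times(D'\cap Y_\beta^{ss}),\qquad D'=\dot w^{-1}\cdot D.$$

Now $D'\cap Y_\beta$ is the sum of its weight spaces, or, if $X=G$, the product of the root subgroups common to $D'$ and $Y_\beta$. So $D''=p_\beta(D'\cap Y_\beta)$ is a direct summand of $Z_\beta$, and for some $m'$,
$$D'\cap Y_\beta^{ss}\cong\mathbb A^{m'}\times(D''\cap Z^{ss}_\beta).$$
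Moreover, $D''$ is stable under $\dot w^{-1}B\dot w\cap L'_\beta$, which is a Borel subgroup of $L'_\beta$. By induction, $D''\cap Z_\beta^{ss}$ has constant cohomology. Hence so do $I$ and $D\cap S_\beta$.

Finally, $D$ is an affine space. Removing the $D\cap S_\beta$ along the norm filtration proves the assertion for $D\cap X^{ss}$. ∎

## 4. Proofs of Theorems A and C

From now on $X$ is $G$, $\mathfrak g$ or $\mathfrak g^*$. We write $Y_\Delta,Z_\Delta,S_\Delta,C_\Delta$ for the objects attached to $\beta=\lambda_\Delta/2$. The special fibre of $S_\Delta$ is $H_\Delta$, and its generic fibre is the orbit labelled $\Delta$. Each fibre of $C_\Delta$ is irreducible, so it is the closure of the corresponding fibre of $S_\Delta$.

In characteristic 0 the three nullcones and their Springer resolutions are identified by the exponential and an invariant form. Everything is defined over $\mathbb Q$, so we pass freely between $K$ and $\mathbb C$.

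### 4.1. Proof of A(a), C(a) and C(b)

Suppose that $H_{\Delta'}$ meets $\overline{H_\Delta}=G\cdot Y_{\Delta,k}$. Then $Y_\Delta\cap S_{\Delta'}$ has nonempty special fibre. By Proposition 3.2 and (3), its generic fibre is nonempty, so $\Delta'\le\Delta$.

Conversely, let $\Delta'\le\Delta$. The closed set $C_\Delta$ contains the generic fibre of the affine space $Y_{\Delta'}$, and hence all of $Y_{\Delta'}$. Thus $H_{\Delta'}\subset\overline{H_\Delta}$. This proves A(a).

Statement C(a) is Proposition 3.1. Statement C(b) is clear for the zero orbit. For the other orbits, (1) and the Bruhat decomposition reduce it to the fact that $Z^{ss}_\Delta$ has constant cohomology. This is Proposition 3.2 for the module $Z_\Delta$, with $D=Z_\Delta$. ∎

### 4.2. The Springer sheaf

Take $\Lambda=\overline{\mathbb Q}_\ell$, and let $\nu$ be the number of positive roots. Let $X_+\subset X$ be the product of the positive root subgroups, or the sum of the positive root spaces. Put
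$$\mu:G\times^BX_+\to X,\qquad\mathcal S=R\mu_*\Lambda[2\nu].$$
Since $\mu$ is proper with smooth source, $\mathcal S=Rj_*\mathcal S_K$. The Springer action of $W$ on $\mathcal S_K$ therefore extends to $\mathcal S$, and gives
$$\mathcal S=\bigoplus_{E\in\operatorname{Irr}W}E\otimes\mathcal S_E$$
with every $\mathcal S_E$ locally acyclic.

**Lemma 4.1.** *The induced action on $\mathcal S_k$ is the Springer action, and the $\mathcal S_{E,k}$ are pairwise nonisomorphic simple perverse sheaves.*

*Proof.* The fibre product of $\mu_k$ with itself is partitioned according to the relative position $w\in W$ of two Borel subgroups. The part indexed by $w$ is irreducible, of dimension $(\nu+l(w))+(\nu-l(w))=2\nu$. As in [BM], it follows that $\mu_k$ is semismall, that $\mathcal S_k$ is semisimple and perverse, and that $\dim\operatorname{End}\mathcal S_k=|W|$.

Taking the stalk at $o$ gives homomorphisms
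$$\Lambda[W]\to\operatorname{End}\mathcal S_k\to\operatorname{End}H^*(G/B).$$
The composite is the classical action on $H^*(G/B)$, because this is so over $K$ and $G/B$ is smooth and proper over $R$. The classical action is the regular representation, so the composite is injective. By the dimension count, the first map is an isomorphism and the second is injective.

The isomorphism gives the assertion about the $\mathcal S_{E,k}$. The injectivity shows that only one action on $\mathcal S_k$ induces the classical action at $o$. The Springer action has this property, so the two actions agree. ∎

Thus $\gamma$ is characterized by $\mathcal S_{\gamma(c),k}=IC(\overline c)$.

### 4.3. Proof of A(b), A(c) and C(c)

Let $d=\dim\mathcal O_\Delta$. Let $J\subset\{\Delta':\Delta'\le\Delta\}$ contain $\Delta$, and suppose that $\bigcup_{\Delta'\in J}\mathcal O_{\Delta'}$ is open in $\overline{\mathcal O_\Delta}$ and rationally smooth. The last condition means that $IC(\overline{\mathcal O_\Delta})$ restricts there to $\Lambda[d]$. Put
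$$S_J=\bigcup_{\Delta'\in J}S_{\Delta'},\qquad\Omega=X\setminus\bigcup_{\Delta'\le\Delta,\ \Delta'\notin J}C_{\Delta'}.$$
Then $\Omega$ is open, and $C_\Delta\cap\Omega=S_J$ by A(a).

On $\Omega_K$, the complex $\mathcal S_{E_\Delta,K}=IC(\overline{\mathcal O_\Delta})$ is $\Lambda_{S_{J,K}}[d]$. Applying $\Psi$ and Proposition 3.1 gives
$$\mathcal S_{E_\Delta,k}|_{\Omega_k}\cong\Lambda_{S_{J,k}}[d]. \tag{4}$$

First take $J=\{\Delta\}$. A simple perverse sheaf is the intermediate extension of any nonzero restriction to an open set. So Lemma 4.1 and (4) give
$$\mathcal S_{E_\Delta,k}=IC(\overline{H_\Delta})=IC(\overline{c_\Delta}). \tag{5}$$
This is A(b). Statements A(a) and A(b) together give A(c).

Every special character is of the form $E_\Delta$ (see [L97]). By A(b), the special orbits are therefore the $c_\Delta$ with $\mathcal O_\Delta$ special. By A(a), the special piece of $c_\Delta$ is $S_{J,k}$, where $J$ labels the complex special piece of $\mathcal O_\Delta$. Complex special pieces are rationally smooth, by work of Beynon–Spaltenstein, Shoji and Kraft–Procesi (see [L97, FJLS]). For this $J$, equations (4) and (5) say that $S_{J,k}$ is rationally smooth. This proves C(c). ∎

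## 5. Proof of Theorem B

We have $\mu^{-1}(S_\Delta)=G\times^B(X_+\cap S_\Delta)$. This scheme has constant cohomology, by Proposition 3.2 with $D=X_+$ and the Bruhat decomposition of $G/B$. Hence (2) is an isomorphism for $\mathcal S|_{S_\Delta}$, and so for each of its direct summands:
$$H^*_c(H_\Delta,\mathcal S_{E,k})\cong H^*_c(\mathcal O_\Delta,\mathcal S_{E,\mathbb C}). \tag{6}$$

**Lemma 5.1.** *The right side of (6) is nonzero if and only if $E$ occurs in $M_\Delta$.*

*Proof.* We work over $\mathbb C$. Put $C=C_G(e)$ and $A=C/C^\circ$, and consider the $A$-module $N=\operatorname{Hom}_W(E,H^*(\mathcal B_e))$. Let $\mathcal K$ be the Verdier dual of $\mathcal S_E|_{\mathcal O_\Delta}$. By duality, we must decide when $H^*(\mathcal O_\Delta,\mathcal K)\ne0$.

This is equivalent to $H^*_G(\mathcal O_\Delta,\mathcal K)\ne0$. Indeed, $G$ is connected, so there is a spectral sequence
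$$H^a(BG)\otimes H^b(\mathcal O_\Delta,\mathcal K)\Rightarrow H_G^{a+b}(\mathcal O_\Delta,\mathcal K),$$
in which the nonzero term with $a=0$ and least $b$ survives.

The odd cohomology of $\mathcal B_e$ vanishes [DLP], as does that of $BC^\circ$. The spectral sequence of the cohomology sheaves of $\mathcal K$ therefore degenerates. Ignoring gradings, it gives
$$H_G^*(\mathcal O_\Delta,\mathcal K)\cong\bigl(H^*(BC^\circ)\otimes N^*\bigr)^A. \tag{7}$$

Let $T_e$ be a maximal torus of $C$ and $L=C_G(T_e)$. Let $W^1$ and $W^0$ be the images of $N_C(T_e)$ and $N_{C^\circ}(T_e)$ in $\operatorname{Aut}T_e$. By conjugacy of maximal tori, $C=C^\circ N_C(T_e)$. Consequently the image $A_0$ of $C_L(e)=C_C(T_e)$ in $A$ is normal, and $A/A_0\cong W^1/W^0$. As an $A$-module,
$$H^*(BC^\circ)=\operatorname{Sym}(X^*(T_e)\otimes\Lambda)^{W^0}.$$

The symmetric algebra of a faithful representation of a finite group contains every irreducible representation of that group. Applying this to $W^1$, we see that the irreducible $A$-modules in $H^*(BC^\circ)$ are exactly those trivial on $A_0$. Hence (7) is nonzero if and only if $N^{A_0}=\operatorname{Hom}_W(E,M_\Delta)$ is nonzero. ∎

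Now let $c\subset H_\Delta$ and $E=\gamma(c)$. By (6) and Lemma 5.1, for every $\Delta'$,
$$E\text{ occurs in }M_{\Delta'}\iff H_c^*(H_{\Delta'},IC(\overline c))\ne0.$$
If the right side holds, then $H_{\Delta'}$ meets $\overline c\subset\overline{H_\Delta}$, so $\Delta'\le\Delta$ by A(a).

For $\Delta'=\Delta$, the set $H_\Delta\cap\overline c$ is a nonempty open subset of $\overline c$. Its top compactly supported intersection cohomology is one-dimensional, so $E$ occurs in $M_\Delta$. Thus $\Delta$ is the greatest label for which $E$ occurs. ∎

**Example.** In type $G_2$ the labels are $0<A_1<\tilde A_1<G_2(a_1)<G_2$. The corresponding modules $M_\Delta$ are
$$\Lambda[W],\quad\operatorname{Ind}_{W(A_1)}^W1,\quad\operatorname{Ind}_{W(\tilde A_1)}^W1,\quad1\oplus\mathrm{refl},\quad1.$$
The nontrivial linear character that is trivial on reflections in short roots occurs only in the first and third. It is the character of the extra unipotent class for $p=3$, which therefore lies in the piece $\tilde A_1$.

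## 6. Singular pieces

In this section $p=2$, and all varieties are over $k$ and reduced. Let $V$ be a 12-dimensional space with a nondegenerate quadratic form $Q$ and polar form $\langle\,,\rangle$. Let $G=SO(V)$, and let $H$ be the piece labelled $(5,3,3,1)$. By (1), it has the same dimension as the complex orbit, namely 50.

Let $N=u-1$ for a unipotent $u\in G$, or $N=x$ for a nilpotent $x\in\mathfrak g$. The $O(V)$-orbit is determined by the Jordan type $(\lambda_1\ge\lambda_2\ge\cdots)$ of $N$ and the function
$$\chi(a)=\min\{b:Q(N^b\ker N^a)=0\}.$$
Its dimension is $66-\sum_i(i\lambda_i-\chi(\lambda_i))$, by [H2]. We need three orbits.

| orbit | in | Jordan type | $\chi(\lambda_i)$ | dimension |
|---|---|---|---|---|
| $c_1$ | $G$ | $(4,4,2,2)$ | $3,3,2,2$ | 50 |
| $c_0$ | $G$ | $(4,3,3,2)$ | $3,2,2,2$ | 48 |
| $c_0'$ | $\mathfrak g$ | $(3,3,3,3)$ | $3,3,3,3$ | 48 |

By the explicit formulas of [X1, §5.1 and Proposition 5.1], each lies in the piece $(5,3,3,1)$. In the notation used there, $c_0$ and $c_1$ have $\varepsilon(4)=\varepsilon(2)=1$.

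The class $c_0$ is the only one with its Jordan type. The regular unipotent class of $SO_6$ is the only one of type $(4,2)$, and it has $\chi(4)=3$ and $\chi(2)=2$. So an orthogonal sum of two regular unipotent elements of $SO_6$ lies in $c_1$.

At a point of $c_0$ or $c_0'$, we shall find a linear map on the tangent space of $\overline H$ that has rank at least 3 and kills the tangent space of the orbit. The tangent space of $\overline H$ then has dimension at least 51. Since $H$ is open in $\overline H$, this proves that $H$ is singular. In both cases we use the derivative of the cubing map at $N$:
$$\Theta(A)=N^2A+NAN+AN^2,\qquad A\in\operatorname{End}V.$$

### 6.1. The group

Write $V=V_1\perp V_2$ with $\dim V_i=6$, and $V_2=F\oplus F'$ with $F$ and $F'$ totally singular. Let $u$ be regular unipotent on $V_1$, and preserve $F$ and $F'$ with a single Jordan block on each. Then $u\in c_0$. Since $u$ is an isometry, $N=u-1$ satisfies
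$$Q(Ny)=\langle y,Ny\rangle,\qquad\langle Ny,y'\rangle=\langle y,u^{-1}Ny'\rangle. \tag{8}$$

Call $v\in\ker N^3$ *good* if $F_v=\operatorname{span}(v,Nv,N^2v)$ is totally singular of dimension 3 and is paired perfectly with some $u$-stable totally singular subspace $F_v'$.

**Step 1: a good vector gives a line in $\overline H$.** Define
$$n_v(y)=\langle y,Nv\rangle v+\langle y,v\rangle Nv.$$
The maps $1+\tau n_v$, for $\tau\in k$, form a root subgroup of $G$. The space $V'=F_v\oplus F_v'$ is nondegenerate and $u$-stable, of Jordan type $(3,3)$. So $u$ has type $(4,2)$ on $V'^\perp$, and is regular there.

The element $u(1+\tau n_v)$ agrees with $u$ on $V'^\perp$, on $F_v$ and on $V'/F_v$. Its restriction to $V'$ is thus a unipotent element of $SO(V')$, and so is a limit of regular unipotent elements. It follows that $u(1+\tau n_v)\in\overline{c_1}\subset\overline H$. Hence
$$un_v\in T_u\overline H.$$

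**Step 2: the value of $\Theta$ on this line.** Fix $y\in V$ and put $a_i=\langle y,N^iv\rangle$. On $F_v$ we have $u^{-1}N=N+N^2$. So (8) gives
$$N^2n_vy=a_1N^2v,\qquad Nn_vNy=a_2Nv+(a_1+a_2)N^2v,\qquad n_vN^2y=a_2Nv.$$
The sum of these is $a_2N^2v$. Since $u$ commutes with $N$ and fixes $N^2v$,
$$\Theta(un_v)\,y=\langle y,N^2v\rangle N^2v. \tag{9}$$

**Step 3: three good vectors.** Cyclic vectors $e\in F$ and $f\in F'$ are good. To construct a third, choose $w_0\in V_1\cap\ker N^2$ with $Q(Nw_0)\ne0$; this is possible because $\chi(2)=2$ on $V_1$. Put $w=aw_0+bNw_0$. Solving first for $a$ and then for $b$, we can arrange that
$$Q(Nw)=Q(Ne+Nf),\qquad Q(w)=Q(e+f).$$
Then $v=e+f+w$ satisfies $N^3v=0$ and $Q(v)=Q(Nv)=0$. By (8),
$$\langle v,Nv\rangle=0,\qquad\langle v,N^2v\rangle=\langle Nv,Nv\rangle=0,\qquad Q(N^2v)=\langle Nv,N^2v\rangle=0.$$
So $F_v$ is totally singular. Each $N^iv$ pairs with $F'$ exactly as $N^ie$ does, so $v$ is good. Also $N^2v=N^2e+N^2f$.

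**Step 4: the rank count.** Let $\theta(A)$ be the bilinear form $(y,y')\mapsto\langle\Theta(A)y,y'\rangle$ on $V_2$. The linear forms $\varphi=\langle\cdot,N^2e\rangle$ and $\psi=\langle\cdot,N^2f\rangle$ on $V_2$ are independent. By (9), the space $\theta(T_u\overline H)$ contains
$$\varphi\otimes\varphi,\qquad\psi\otimes\psi,\qquad(\varphi+\psi)\otimes(\varphi+\psi).$$
These three bilinear forms are linearly independent.

On the other hand, $T_uc_0$ is contained in the tangent space $[\operatorname{End}V,N]$ of the $GL(V)$-class of $u$. We have $\Theta([A,N])=[A,N^3]$. Since $V_2\subset\ker N^3$, equation (8) gives $\theta([A,N])=0$. Therefore $\dim T_uH\ge48+3$, and $H$ is singular at $u$.

The same holds in $Spin_{12}$. The central isogeny to $SO_{12}$ is a homeomorphism, matches classes and pieces, and is an isomorphism on root subgroups. So the three lines lift to the closure of the corresponding piece. The composite of $\theta$ with the differential of the isogeny then has rank at least 3 on the tangent space of that closure, and kills the tangent space of the 48-dimensional class.

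### 6.2. The Lie algebra and its dual

Here $\mathfrak g=\{y\in\operatorname{End}V:\langle yv,v\rangle=0\text{ for all }v\}$.

Let $M$ have basis $e_1,f_1,e_2,f_2$, with dual coordinates $a_1,b_1,a_2,b_2$. Let $q=a_1b_1+a_2b_2$, with polar form $\omega$. Realize $V$ as $M\otimes k[t]/(t^3)$, with
$$Q(m_0+m_1t+m_2t^2)=\omega(m_0,m_2)+q(m_1)+b_1(m_2)^2.$$
The polar form is $\langle mt^i,m't^j\rangle=\delta_{i+j,2}\,\omega(m,m')$, which is nondegenerate. Multiplication by $t$ is an element $x\in\mathfrak g$ of Jordan type $(3,3,3,3)$, and $Q(x^2f_1)=1$. So $x\in c_0'$.

Define endomorphisms of $M$ by the following rules, with unlisted basis vectors sent to 0:
$$y_1:\ f_1\mapsto e_2,\ f_2\mapsto e_1;\qquad y_2:\ f_1\mapsto f_2,\ e_2\mapsto e_1;\qquad z:\ e_1\mapsto f_2,\ e_2\mapsto f_1.$$
Each satisfies $\omega(ym,m)=0$ for all $m$. Their $t$-linear extensions therefore lie in $\mathfrak g$ and commute with $x$. Checking on the basis gives $[z,y_1]=\mathrm{id}_V$.

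Grade $V$ by
$$\deg e_1t^i=2i,\qquad\deg f_1t^i=2i-4,\qquad\deg e_2t^i=\deg f_2t^i=2i-2.$$
The corresponding cocharacter preserves $Q$. Its weights $4,2,0,-2,-4$ have multiplicities $1,3,4,3,1$, so it is conjugate to $\lambda_{(5,3,3,1)}$. The degree 2 part of $\mathfrak g$ is therefore contained in $\overline H$. It contains $x,y_1,y_2$, so $y_1,y_2\in T_x\overline H$.

The element $1+\epsilon z\in G(k[\epsilon]/(\epsilon^2))$ fixes $x$ and preserves $\overline H$. Hence $T_x\overline H$ is stable under $\operatorname{ad}z$, and so contains $[z,y_1]=\mathrm{id}_V$.

With $N=x$, we have
$$\Theta(y_1)=x^2y_1,\qquad\Theta(y_2)=x^2y_2,\qquad\Theta(\mathrm{id}_V)=x^2.$$
These are linearly independent, because $y_1,y_2,\mathrm{id}$ are independent on $M$. The cubing map vanishes on $c_0'$, so $\Theta$ kills $T_xc_0'$. Thus $\dim T_xH\ge51$, and $H$ is singular at $x$.

Finally, $\mathfrak g\cong\bigwedge^2V\cong\mathfrak g^*$ as $G$-modules. An isomorphism of modules preserves the strata $S_\beta$, so the piece in $\mathfrak g^*$ is singular too.

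### 6.3. Larger groups

**Lemma 6.1.** *Let $G$ be any connected reductive group, let $T_0\subset G$ be a torus, and let $L=C_G(T_0)$. Identify $X^{T_0}$ with $L$, $\mathfrak l$ or $\mathfrak l^*$. Each piece for $L$ lies in a piece for $G$. If the former is singular, so is the latter.*

*Proof.* The index $\beta$ of the stratum of an unstable point $x\neq o$ is the conjugacy class of its normalized optimal cocharacters. By Kempf's theorem [Ke], the optimal parabolic subgroup contains the stabilizer of $x$, and each of its maximal tori contains an optimal cocharacter. If $x\in X^{T_0}$, choose such a maximal torus containing $T_0$. It lies in $L$, so $x$ is $L$-unstable and its $L$-optimal cocharacters are $G$-optimal.

It follows that $H_\Delta^{T_0}$ is a union of pieces for $L$, all with the same norm $\|\beta\|$. By (H2), each is closed in this finite union, and hence also open. If $H_\Delta$ is smooth, then its fixed locus under the torus $T_0$ is smooth, and so is each of these pieces. ∎

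Apply the lemma to $\mathbb G_m^{n-6}\times SO_{12}\subset SO_{2n}$, for all three choices of $X$. In simply connected $E_7$ and in $E_8$, apply it with $X=G$ to a Levi subgroup of type $D_6$, whose derived group is $Spin_{12}$. The complex orbit $(5,3,3,1)$ is regular in a Levi subalgebra of type $D_3+A_2$, so its label in $E_7$ and $E_8$ is $A_3+A_2$. This proves Theorem D. ∎

By (1), every piece is still the image of a smooth variety under a finite universal homeomorphism. Theorem D shows that this statement cannot be strengthened to smoothness.
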